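\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\ttx}[1]{\texttt{#1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title{The Maximum Frequency of a Data Stream with $L_2$ Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The largest frequency $\|f\|_\infty$ of a data stream over a universe of size $n$ is usually estimated by finding all of the heavy hitters. This spends $\log n$ bits on the name of each one, although no name appears in the answer. In 2006 Cormode asked whether this dependence on the universe can be reduced. For insertion-only streams the question has been settled for additive error $\eps\|f\|_1$, and for additive error $\eps\|f\|_2$ when $\eps$ is a constant. For general $\eps$, the best known bound with $L_2$ error is $O(\eps^{-2}\log(1/\eps)\log n)$ bits.

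We give a one-pass algorithm that estimates $\|f\|_\infty$ to within $\eps\|f\|_2$, and finds an item whose frequency is that close to the maximum, using $O(\eps^{-2}\log(1/\eps))+\polylog(n)$ bits. It works for insertion-only streams in any order, and needs neither a random oracle nor advance knowledge of $\|f\|_2$. The bound is optimal up to a constant factor whenever $\polylog(n)\le 1/\eps\le n^{1/2-\Omega(1)}$.

The same data structure answers $L_2$ point queries using $O(\eps^{-2}\log\log n)+\polylog(n)$ bits. This improves on the $O(\eps^{-2}\log n)$ bits of Countsketch, which is optimal when deletions are allowed.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

One of the first questions to ask about a stream of network packets, search queries or votes is how often its most popular item occurs. Formally, an \emph{insertion-only} stream is a sequence $i_1,\dots,i_m\in[n]$, and its \emph{frequency vector} $f$ records the number of occurrences $f_i$ of each item $i$. An algorithm reads the stream once, in a worst-case order that is fixed in advance, and is charged for every bit it stores, including random bits. As is customary, we assume $m\le\poly(n)$.

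Alon, Matias and Szegedy \cite{AMS} showed that approximating $\|f\|_\infty=\max_i f_i$ with small relative error takes $\Omega(n)$ bits, so one settles for additive error. The two standard choices are $\eps\|f\|_1$ and $\eps\|f\|_2$. The second can be much smaller. If one item occurs $\sqrt m$ times and all others occur once, then $L_2$ error detects this item with constant $\eps$, whereas $L_1$ error needs $\eps\approx 1/\sqrt m$.

\begin{definition}\label{def:problems}
The \emph{$L_\infty$ estimation} problem asks for a value $v$ with $|v-\|f\|_\infty|\le\eps\|f\|_2$. The \emph{approximate mode} problem asks for an item $\ell$ with $f_\ell\ge\|f\|_\infty-\eps\|f\|_2$. The \emph{point query} problem asks, for a fixed item $i$ that is revealed only after the stream, for a value $\hat f_i$ with $|\hat f_i-f_i|\le\eps\|f\|_2$. Each answer must be correct with probability at least $2/3$.
\end{definition}

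The known algorithms for the first two problems find every item with $f_i\ge\eps\|f\|_2$. Countsketch \cite{CCF} does so in $O(\eps^{-2}\log^2n)$ bits, CountSieve \cite{BCIW} in $O(\eps^{-2}\log(1/\eps)\log n\log\log n)$ bits, and BPTree \cite{BPTree} in $O(\eps^{-2}\log(1/\eps)\log n)$ bits. No algorithm of this kind can use fewer than $\Omega(\eps^{-2}\log(\eps^2n))$ bits, since it has to write down the list. Question 3 of the 2006 IITK list of open problems, posed by Cormode \cite{IITK}, asks whether $\|f\|_\infty$ can be estimated with $L_1$ or $L_2$ error in less space than heavy hitters algorithms use, and in particular with a smaller dependence on the size of the universe.

For $L_1$ error, Bhattacharyya, Dey and Woodruff \cite{BDW} answered this with an algorithm that uses $O(\eps^{-1}\log(1/\eps)+\log n)$ bits. They sample $\poly(1/\eps)$ updates, after which short hash values can replace names. No such sample can work for $L_2$ error, as it would almost surely miss the frequent item in the example above. For $L_2$ error and constant $\eps$ the question was resolved by \cite{BCIW,BPTree}. It has remained open whether $\eps^{-2}$ must be multiplied by $\log n$.

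\begin{figure}[t]
\centering\small
\begin{tabular}{|c|c|c|c|}
\hline
Problem & Previous U.B. & Our U.B. & L.B.\\ \hline
$L_\infty$ Estimation & $O(\eps^{-2}\log(1/\eps)\log n)$ \cite{BPTree} & $O(\eps^{-2}\log(1/\eps))$ & $\Omega(\eps^{-2}\log(1/\eps))$\\ \hline
Approximate Mode & $O(\eps^{-2}\log(1/\eps)\log n)$ \cite{BPTree} & $O(\eps^{-2}\log(1/\eps))$ & $\Omega(\eps^{-2}\log(1/\eps))$\\ \hline
Point Query & $O(\eps^{-2}\log n)$ \cite{CCF} & $O(\eps^{-2}\log\log n)$ & $\Omega(\eps^{-2})$\\ \hline
\end{tabular}
\caption{Upper bounds (U.B.) and lower bounds (L.B.), in bits, for error $\eps\|f\|_2$ in insertion-only streams. Our upper bounds have an additional additive $\polylog(n)$ term. The lower bounds are stated for $\eps\ge n^{-1/2+\Omega(1)}$.}\label{fig:results}
\end{figure}

\subsection{Our Contributions}

We show that the factor $\log n$ can be removed entirely. Theorem \ref{thm:main} solves $L_\infty$ estimation and the approximate mode problem using
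\[O(\eps^{-2}\log(1/\eps))+\polylog(n)\]
bits. Together with a simple lower bound (Theorem \ref{thm:lb}), this determines the space complexity of both problems to be $\Theta(\eps^{-2}\log(1/\eps))$ for $\log^Cn\le1/\eps\le n^{1/2-\gamma}$, where $C$ is an absolute constant and $\gamma>0$ is any constant. Throughout this range we improve on BPTree by a factor of $\Theta(\log n)$. In the part of the range where $1/\eps=n^{o(1)}$, we use asymptotically less space than it takes to name the heavy hitters.

We then show that $O(\eps^{-2}\log\log n)+\polylog(n)$ bits suffice for point queries (Theorem \ref{thm:point}). With deletions, point queries require $\Omega(\eps^{-2}\log m)$ bits as long as $1/\eps$ is at most a small power of $m$ \cite{BGW,BGLWWZ}, so this separates the two models. Figure \ref{fig:results} summarizes the bounds.

We have not optimized the additive term, and our bounds are not tight when $1/\eps<\log^Cn$. Our concern is space only: the algorithms as described take $\poly(n)$ time per update.

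\subsection{Our Techniques}

Let $H\approx\eps\|f\|_2$ be the permitted error and let $k\approx\eps^{-2}$. Imagine that the stream lasts for $H$ units of time. Sample each update with probability $1/H$, and follow a sampled item for as long as it keeps occurring about once per unit. Item $i$ is sampled $f_i/H$ times in expectation and is followed for at most $f_i$ units each time. Thus at an average moment only $\|f\|_2^2/H^2\approx k$ items are being followed. Schemes of this type include sample-and-hold \cite{EV} and pick-and-drop \cite{BO}, and versions that avoid storing full names appear in \cite{BKSV,BGLWWZ}.

The closest earlier algorithm is that of Velusamy and Yu \cite{VY}. They find $L_2$ heavy hitters whose occurrences are at uniformly random positions, given $\|f\|_2$ and a random oracle. They use the accounting above, and check a candidate over windows of doubling length. In each window they consider only the items that could have been sampled there, so that a short hash value identifies the candidate, and they let the candidates take turns with one larger workspace. Our hierarchy of lists has the same shape. We add the following components, which give accurate counts and handle worst-case order.

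First, in Section \ref{sec:monitor} we build counters with $O(\log k+\log\log n)$ bits. Jayaram and Woodruff \cite{JW} shortened the counters of a sketch by sampling updates, which is accurate when the updates do not cancel too much. In our setting the updates to a heavy item may be a tiny fraction of the updates to its hash bucket, so we sample entire \emph{pieces} of the stream instead. Pieces are cut according to the growth of the $L_2$ norm, like the rounds of CountSieve \cite{BCIW}. In each piece we sketch a single random bucket, and extract from it a non-negative increment for the counter.

Second, a bound on the space at an average moment is not enough, since the heavy item may arrive exactly when the memory is crowded. In Section \ref{sec:clock} we define time by a \emph{clock} that advances whenever a certain potential, summed over all time scales, is too large. The total number of advances is controlled by $\|f\|_2^2$ with no logarithmic loss. The clock uses its own randomness, so the rest of the analysis can treat it as fixed.

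Third, the heavy item may arrive in bursts, and then be absent at almost every moment at which we look for it. We therefore divide each unit of time into many ticks, and we let a burst of $T$ occurrences enter the hierarchy directly at level $\log T$. A covering argument, in the style of the rising sun lemma, shows that most occurrences of a heavy item belong to a burst from which it can climb to the top (Section \ref{sec:linf}).

Finally, we do not know $H$. As in \cite{JW}, we keep only the guesses close to a non-decreasing rough estimate, and let each guess ignore a negligible prefix of the stream. On its own this would cost a factor of $\log(1/\eps)$. We avoid the loss by giving each clock a memory budget that grows with the stream.

\subsection{Preliminaries}\label{sec:prelim}

We write $f^t$ for the frequency vector of the first $t$ updates, and $e_i$ for the $i$-th unit vector. Logarithms are base $2$, and $n$ is sufficiently large. An event holds \emph{with high probability} (w.h.p.) if it fails with probability $n^{-c}$, where $c$ can be made any desired constant. We may assume $\eps^{-2}\le n$, since otherwise exact counters fit in $O(\eps^{-2}\log(1/\eps))$ bits.\footnote{For point queries, exact counters suffice once $\eps^{-2}\ge n^2$. Our proofs only use $k\le\poly(n)$, so they cover the range in between.} Given a power of four $k\le\poly(n)$, we set
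\[
\lambda=\lceil c_1\log n\rceil,\qquad D=2^{16}k\lambda,\qquad P=2^{\lceil\log(D\lambda)\rceil},\qquad R=P^3,
\]
where $c_1$ is a sufficiently large constant. Note that $\log R=O(\log k+\log\log n)$. We use two known sketches. In both, $z$ is a fixed integer vector with entries bounded by $\poly(n)$.

\begin{fact}[\cite{AMS}]\label{fact:ams}
There is a linear sketch of $O(\log^2n)$ bits from which one can compute a value $N(z)$ with $\|z\|_2\le N(z)\le2\|z\|_2$ w.h.p.
\end{fact}

\begin{fact}[$L_2$ sampling \cite{JWperfect}; see also \cite{MW}]\label{fact:sampler}
There is a one-pass algorithm using $\polylog(n)$ bits which, for $z\ne0$, w.h.p.\ returns an index $i$ and a value $\hat z\in[|z_i|/2,2|z_i|]$. The distribution of $i$ is within total variation distance $n^{-c}$ of the distribution $(z_j^2/\|z\|_2^2)_{j\in[n]}$, for any desired constant $c$.
\end{fact}

By linearity, the sketch of $z$ in Fact \ref{fact:ams} also gives $N(z-ae_i)$ for every $i\in[n]$ and every integer $|a|\le\poly(n)$. Each sketch we use is started with fresh randomness. By a union bound we may therefore assume that it is correct on all prefixes of its input and all such shifts, even if we later stop it at a time that depends on its own output. Space bounds that hold w.h.p.\ are made worst-case by aborting when they are exceeded.

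\section{Short Counters via Sampling}\label{sec:monitor}

In this section we give a data structure, \ttx{Monitor}, which counts the occurrences of listed items up to an additive error $T/10$. Its cost per item does not depend on $T$. Fix a function $\varphi:[n]\to[R^{40}]$, and call $\varphi(i)$ the \emph{fingerprint} of $i$. The list stores only fingerprints. However, each time a counter increases, the monitor \emph{reports} the full name of the item responsible. The data structure is given in Figure \ref{fig:monitor}. By repeating every update $R^8$ times inside the monitor, we may assume that $\theta$ and $\eta$ there are positive integers. The statement of the next lemma is unaffected by this scaling.

\begin{figure}[t]
\fbox{\parbox{0.97\textwidth}{\ttx{Monitor}: short counters with integer threshold $T\ge1$. Set $\theta=T/R^3$ and $\eta=T/R^8$.
\begin{enumerate}[topsep=2pt,itemsep=0pt]
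\item Keep a list of at most $R$ \emph{entries}, each consisting of a fingerprint and a counter. To \textbf{list} an item $i$, append $(\varphi(i),0)$ unless some entry already has fingerprint $\varphi(i)$.
\item Cut the input into \emph{pieces}. Sketch the current piece $z$ by Fact \ref{fact:ams}, and end it as soon as $N(z)\ge\theta$.
\item When the first update of a piece arrives, draw $r\in[R]$ uniformly. If there is an $r$-th entry, say with fingerprint $b$, use a second sketch for the vector $y$ of those updates in the piece whose fingerprint is $b$.
\item When such a piece ends, look for the first pair $(i,a)$ with $\varphi(i)=b$, $a\ge3\eta$ an integer, and $N(y-ae_i)\le2\eta$. If there is one, \textbf{report} $i$ and add $Rq$ to the counter of the entry, where $q=\eta\lfloor a/\eta-2\rfloor$. Counters are truncated at $RT$.
\end{enumerate}}}
\caption{Counting listed items by sampling pieces of the stream.}\label{fig:monitor}
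\end{figure}

\begin{lemma}[Counting Lemma]\label{lem:monitor}
Suppose that $\varphi$, the input stream, and the requests to list items are independent of the randomness of \ttx{Monitor}. Then w.h.p.\ the following hold at all times.
\begin{enumerate}[label=(\alph*),topsep=2pt,itemsep=0pt]
\item Every reported item has occurred at least $\eta$ times. The counter of the entry with fingerprint $b$ is at most $T/10$ plus the total frequency of the items that have fingerprint $b$ and frequency at least $\eta$.
\item Suppose that an entry with fingerprint $\varphi(i)$ exists before update $s+1$, and let $z$ be the frequency vector of updates $s+1,\dots,t$. If
\[\|z\|_2^2\le RT^2\qquad\text{and}\qquad\sum_{j\ne i:\ \varphi(j)=\varphi(i)}z_j^2<\eta^2,\]
then after update $t$ the counter of this entry is at least $z_i-T/10$.
\end{enumerate}
The space used is $O(\log R)$ bits per entry, plus $O(\log^2n)$ bits.
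\end{lemma}

\begin{proof}
Draw both sketches for every piece, whatever the value of $r$. Fix them so that they are correct for every entry that could be chosen. The pieces are now fixed. Each has $L_2$ norm at most $\theta+1\le2\theta$, and each completed piece has norm at least $\theta/2$.

Define the \emph{credit} of an entry in a piece to be the value $q$ that Step 4 would produce if this entry were chosen. The credit is $0$ if Step 4 would find no pair, or if the entry does not exist when the piece begins. A pair $(i,a)$ that passes the test has $|y_i-a|\le2\eta$, and so
\begin{equation}\label{eq:credit}
\eta\le q\le y_i\qquad\text{and}\qquad q\ge y_i-5\eta .
\end{equation}

The only remaining randomness is in the choices of $r$. Consider one entry, and a run of consecutive pieces in which its total credit is $S\le RT$. The amount added to its counter in this run, before truncation, is a sum of independent variables in $[0,2R\theta]=[0,2T/R^2]$. It has mean $S$, and hence variance at most $2T^2/R$. By Bernstein's inequality it is within $T/20$ of $S$ except with probability $e^{-\Omega(R)}$. Since $R\ge\lambda^6$, w.h.p.\ this holds for all entries and all such runs.

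It follows that a counter never exceeds its total credit by more than $T/20$; if the total credit is above $RT$, this is due to the truncation. Together with \eqref{eq:credit}, this proves (a).

For (b), consider a completed piece that lies within updates $s+1,\dots,t$, and let $y$ be its restriction to fingerprint $\varphi(i)$. No item $j\ne i$ can pass the test, as $y_j<\eta$. If $y_i\ge3\eta$ then the pair $(i,y_i)$ does pass. So in all cases the credit lies in $[y_i-5\eta,y_i]$. Squared norms of non-negative vectors are superadditive, so there are at most $\|z\|_2^2/(\theta/2)^2\le4R^7$ such pieces. At most two further pieces meet updates $s+1,\dots,t$, and they hold at most $4\theta$ occurrences of $i$. The total credit of the inner pieces is therefore at most $z_i\le RT$, and at least
\[z_i-20R^7\eta-4\theta\ge z_i-T/20 .\]
This gives (b).

As for space, a fingerprint takes $40\log R$ bits, and a counter is a multiple of $\eta$ that is at most $R^9\eta$. Only two sketches are stored at a time.
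\end{proof}

\section{Rescaling Time}\label{sec:clock}

We now construct the clock. In this section and in Sections \ref{sec:alg} to \ref{sec:climb}, we are given a power of two $H$ with $P\le H\le\poly(n)$. With update $t$ we also receive a \emph{budget} $K_t$. The budgets are a fixed non-decreasing sequence of powers of two, and we are promised that
\begin{equation}\label{eq:promise}
1\le K_t\le k\qquad\text{and}\qquad\|f^t\|_2\le K_tH/\sqrt k .
\end{equation}
In particular $\|f\|_2^2\le kH^2$. On a first reading one may take $K_t=k$ for all $t$.

The clock is a counter that starts at $0$, and we call its values \emph{ticks}. For a set $S$ of ticks, let $f^t(S)$ be the frequency vector of those updates among the first $t$ that arrive while the clock is in $S$, and let $f(S)=f^m(S)$.

\begin{definition}
A \emph{block} is a dyadic interval $B=[a2^j,(a+1)2^j)\subseteq[0,PH)$ of ticks, where $a,j\ge0$ are integers. Its \emph{window} $W(B)$ consists of $B$ and the $|B|$ ticks that follow it. The window is \emph{open} while it contains the clock, and its \emph{scale} is $x=|B|/P$. The \emph{load} at time $t$ of a window $W$ of scale $x$ is
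\[
w^t(W)=\sum_{i\in[n]}g_x\big(f^t_i(W)\big),\qquad\text{where}\quad g_x(z)=\frac{z^2}{x\lambda}+\min\Big\{z,\frac{z^3}{x^2}\Big\}.
\]
\end{definition}

The first term of $g_x$ will control the noise in a window, and the second will control the number of candidates. By the choice of $c_1$ there are at most $\lambda$ scales. Every tick lies in at most two windows of each scale. We first check that loads can be estimated.

\begin{lemma}\label{lem:load}
Using $\polylog(n)$ bits per open window $W$, we can maintain values $\hat w^t(W)$ such that w.h.p.\ $w^t(W)\le\hat w^t(W)\le64w^t(W)$ for all $t$.
\end{lemma}

\begin{proof}
Let $z=f^t(W)$, which we may assume is non-zero, and let $h(a)=g_x(a)/a^2$. Then $w^t(W)=\|z\|_2^2\,\mathbb E[h(z_i)]$, where $i$ is an $L_2$ sample from $z$. The function $h$ takes values in $[1/(x\lambda),2/x]$. So by a Chernoff bound, the average of $h(z_i)$ over $O(\lambda^2)$ independent samples from Fact \ref{fact:sampler} is w.h.p.\ within a factor of $2$ of $\mathbb E[h(z_i)]$. Replacing $z_i$ by $\hat z$ changes $h$ by a factor of at most $2$. We output $4N(z)^2$ times the average of the values $h(\hat z)$.
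\end{proof}

The rule for the clock is as follows. \emph{After update $t$, advance the clock one tick at a time for as long as the sum of $\hat w^t(W)$ over the open windows exceeds $2^{12}K_tH$.} An advance closes some windows and opens empty ones, so it never increases the total load.

\begin{lemma}[Clock Lemma]\label{lem:clock}
The clock uses $\polylog(n)$ bits, and w.h.p.\ it has the following properties.
\begin{enumerate}[label=(\alph*),topsep=2pt,itemsep=0pt]
\item It never reaches $PH$.
\item At every time $t$, the total load of the open windows is at most $2^{16}K_tH$.
\item Every window $W$ of scale $x$ satisfies $\|f(W)\|_2^2\le DHx$.
\end{enumerate}
\end{lemma}

\begin{proof}
At most $2\lambda$ windows are open at a time, which gives the space bound. Assume that all estimates from Lemma \ref{lem:load} are correct.

For (a), fix a time $t$ and an item $i$, and write $a=f^t_i$. The counts $z=f_i^t(W)$ in the windows of one scale $x$ are each at most $a$, and they sum to at most $2a$. Since $xg_x(z)=z^2/\lambda+z\min\{x,z^2/x\}$, summing over all windows of all scales gives
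\[
\sum_W x\,g_x\big(f^t_i(W)\big)\le\sum_x\Big(\frac{2a^2}{\lambda}+2a\min\Big\{x,\frac{a^2}{x}\Big\}\Big)\le2a^2+8a^2 .
\]
Here we used that the scales are distinct powers of two, so that the minima sum to at most $4a$.

Now charge to each advance the total load of the windows that are open just before it. A window of scale $x$ takes part in at most $2Px$ advances, and loads are non-decreasing. So the advances made before update $t+1$ are charged at most $20P\|f^t\|_2^2$ in total. On the other hand, an advance made with budget $K$ is charged more than $2^{12}KH/64=64KH$. Applying \eqref{eq:promise} at the last time when the budget is $K$, the number of such advances is at most
\[\frac{20PK^2H^2/k}{64KH}=\frac{5}{16}\cdot\frac Kk\cdot PH .\]
Summing over the powers of two $K\le k$ gives at most $\frac58PH$ advances.

For (b), when the clock stops advancing after update $t-1$, the total load is at most $2^{12}K_tH$. We have $g_x(z+1)\le8g_x(z)+g_x(1)$ for all integers $z\ge0$. The values $g_x(1)$ of the open windows sum to at most $4P/\lambda+2\lambda\le6H$. So after update $t$ the total load is at most $8\cdot2^{12}K_tH+6H\le2^{16}K_tH$.

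Finally, (b) and the first term of $g_x$ give $\|f(W)\|_2^2\le x\lambda\cdot2^{16}kH$, which is (c).
\end{proof}

\section{$L_\infty$ Estimation}\label{sec:linf}

We first give an algorithm with additive error $O(H)$ under the promise \eqref{eq:promise}. We remove the promise in Section \ref{sec:unknown}.

\subsection{The Algorithm for a Known Error Scale}\label{sec:alg}

A \emph{node} is a block $B$ of length at least $P$. Its \emph{threshold} $T_B=|B|/P\in\{1,2,4,\dots,H\}$ is the scale of its window. The nodes form a binary tree under inclusion, and the window of a node is contained in the window of its parent. The root is $[0,PH)$. It has threshold $H$, and by Lemma \ref{lem:clock}(a) its window contains the whole stream.

For each item $i$ and tick $u\in[0,PH)$ we have a bit $X(i,u)$. These bits are $\lambda$-wise independent with mean $1/H$. If $X(i,u)=1$ we say that $i$ is \emph{marked} at $u$. For a block $B$, the \emph{class} $C(B)$ is the set of items that are marked at some tick of $B$. Membership in $C(B)$ can be tested from the $O(\lambda^2)$-bit seed of $X$.

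Each node runs a monitor on the items of its class. An item enters the tree when it has a burst in a block where it is marked, and it moves up whenever its counter reaches the threshold. The full algorithm is given in Figure \ref{fig:main}.

\begin{figure}[t]
\fbox{\parbox{0.97\textwidth}{\ttx{MaxEstimator}$(H)$

\textbf{Initialization:} Start the clock. Independently draw the marks $X$ and a pairwise independent function $\varphi:[n]\to[R^{40}]$.

\textbf{Processing:} Give each update to the load estimates, to the sketches of Step 2, and to the monitors in decreasing order of threshold. Then advance the clock according to its rule.
\begin{enumerate}[topsep=2pt,itemsep=0pt]
\item \emph{Monitors.} While the window of a node $B$ is open, run \ttx{Monitor} with threshold $T_B$ on the updates to items of $C(B)$. Discard it when the window closes.
\item \emph{Bursts.} While the clock is in a block $I$ with $|I|\le H/2$, sketch the vector $z$ of updates to items of $C(I)$. When the clock leaves $I$, look for the first pair $(i,a)$ with $a\ge|I|$ and $N(z-ae_i)\le|I|/2$. If there is one, \textbf{offer} $i$ to the node of threshold $|I|$ that contains $I$.
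\item \emph{Promotions.} When a report at a non-root node $B$ raises a counter from below $T_B$ to at least $T_B$, \textbf{offer} the reported item to the parent of $B$.
\item \emph{Offers.} An item offered to $B$ at time $t$ is listed in the monitor of $B$. The exception is when this would create an entry and make the list longer than $64\hat w^t(W(B))/H+2\lambda+1$. In that case the offer is \emph{refused}.
\end{enumerate}
\textbf{Recovery:} Let $\hat f_i$ be the counter of the root entry with fingerprint $\varphi(i)$, or $0$ if there is none. Let $v$ be the largest counter at the root, and let $\ell$ be the item whose report last increased $v$. Initially $v=0$ and $\ell=1$.}}
\caption{Our algorithm for additive error $O(H)$.}\label{fig:main}
\end{figure}

The clock does not depend on the rest of the algorithm. For the analysis we fix its randomness so that Lemmas \ref{lem:load} and \ref{lem:clock} hold. All vectors $f^t(S)$ are then fixed, and every list has length $O(k+\lambda)\le R$. The input and the offers received by a monitor depend on other monitors only through the descendants of its node, so Lemma \ref{lem:monitor} applies to it. Let $\mathcal E_0$ be the high probability event that the conclusions of Lemma \ref{lem:monitor} hold for all monitors and that all sketches in Step 2 are correct.

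\subsection{Bounding the Number of Offers}\label{sec:offers}

We first show that offers are rarely refused. Call an item $i$ \emph{frequent} at a node $B$ if $f_i(W(B))\ge T_B/R^9$. Say that $i$ \emph{collides} at $B$ if $\varphi(i)=\varphi(j)$ for some $j\ne i$, where both $i$ and $j$ belong to $C(B)$ and are frequent at $B$. A node $B$ is \emph{spoiled} by $i$ if $i$ is frequent at $B$ and collides at some proper descendant of $B$.

On $\mathcal E_0$, every item that is reported at $B$ or offered to $B$ belongs to $C(B)$ and is frequent at $B$. For reports and promotions this follows from Lemma \ref{lem:monitor}(a). For bursts it holds because a pair that passes the test has $z_i\ge|I|/2$.

\begin{lemma}\label{lem:offers}
W.h.p., no offer is refused at any node that is spoiled by at most one item.
\end{lemma}

\begin{proof}
Assume $\mathcal E_0$. We claim that if $i$ is offered to $B$ at time $t$, and $i$ collides at no proper descendant of $B$, then
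\begin{enumerate}[label=(\roman*),topsep=2pt,itemsep=0pt]
\item $f_i^t(W(B))\ge T_B/4$, and
\item $i$ is marked in some block $I\subseteq B$ with $f_i^t(I)\ge|I|/2$.
\end{enumerate}
We use induction on $T_B$. Both statements are immediate for a burst. Suppose that $i$ is promoted from a child $B'$. Since $i$ does not collide at $B'$, it is the only item of $C(B')$ that is frequent at $B'$ and has fingerprint $\varphi(i)$. Hence its entry was created by an earlier offer of $i$ itself, and (ii) follows by induction. Moreover, Lemma \ref{lem:monitor}(a) gives $f_i^t(W(B'))\ge\frac9{10}T_{B'}\ge T_B/4$, which implies (i).

Now fix $B$ and $t$, and write $W=W(B)$. Let $Z$ be the set of pairs $(i,u)$ such that $i$ satisfies (i) and $u$ lies in a block $I\subseteq B$ with $f_i^t(I)\ge|I|/2$. This set does not depend on the marks. For each $i$ the maximal such blocks are disjoint, so they cover at most $2f_i^t(W)$ ticks. Since $z\le16g_{T_B}(z)$ for $z\ge T_B/4$, we obtain $|Z|\le32w^t(W)$.

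Let $Y$ be the number of marked pairs in $Z$, and let $\mu=|Z|/H$. By $\lambda$-wise independence we have $\mathbb E\binom Y\lambda\le\mu^\lambda/\lambda!$, so Markov's inequality gives
\[\Pr[Y\ge2\mu+2\lambda]\le\Big(\frac{\mu}{2\mu+\lambda}\Big)^\lambda\le2^{-\lambda}.\]
Thus w.h.p.\ $Y\le64\hat w^t(W)/H+2\lambda$ for all $B$ and $t$. By the claim, each item offered to $B$ by time $t$ either spoils $B$ or contributes to $Y$. So if at most one item spoils $B$, then all of these items fit in the list.
\end{proof}

A node can have polynomially many descendants, and collisions will occur at some of them. The next lemma shows that these collisions are unlikely to involve an item that is frequent at the node.

\begin{lemma}\label{lem:spoil}
Fix a node $B$, an item $i^*$ and a tick $u$. Conditioned on $X(i^*,u)=1$, the probability that some item other than $i^*$ spoils $B$ is at most $R^{-2}$.
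\end{lemma}

\begin{proof}
Let $B'$ be a proper descendant of $B$ with threshold $T'$. Under the conditioning, the marks of the other items are still pairwise independent. So an item other than $i^*$ lies in $C(B')$ with probability at most $PT'/H$, and two such items both do with probability at most $(PT'/H)^2$. By Lemma \ref{lem:clock}(c), at most $DHR^{18}/T'$ items are frequent at $B'$. Hence an item $i\ne i^*$ that is frequent at $B'$ collides there with probability at most
\[
\frac{PT'}{H}\Big(1+\frac{PT'}H\cdot\frac{DHR^{18}}{T'}\Big)R^{-40}\le\frac{PT'}{H}R^{-21}\le\frac{P f_i(W(B'))}{HR^{12}},
\]
where the term $1$ accounts for a collision with $i^*$. The last bound also holds if $i$ is not frequent at $B'$, since it then cannot collide there.

The values $f_i(W(B'))$ sum to at most $2\lambda f_i(W(B))$ over all descendants $B'$. By Lemma \ref{lem:clock}(c), the values $f_i(W(B))$ sum to at most $R^9\|f(W(B))\|_2^2/T_B\le R^9DH$ over the items that are frequent at $B$. The union bound therefore gives $2\lambda PD/R^3\le R^{-2}$.
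\end{proof}

\subsection{Following a Heavy Item to the Root}\label{sec:climb}

Fix an item $i^*$ with $f_{i^*}\ge112H$. For a set $S$ of ticks, let $a(S)$ be the number of the first $112H$ occurrences of $i^*$ that arrive while the clock is in $S$. A block $I$ is \emph{dense} if $a(I)\ge|I|$. By Lemma \ref{lem:clock}(c), a dense block satisfies $|I|^2\le DH|I|/P$, and so $|I|\le H/\lambda\le H/2$. The maximal dense blocks are disjoint, and they contain all $112H$ occurrences. Each of them satisfies
\begin{equation}\label{eq:dense}
|I|\le a(I)<2|I|,
\end{equation}
because the block of twice the length that contains it is not dense.

Call a maximal dense block $I$ \emph{good} if, for every power of two $y$ with $|I|\le y\le H/2$, the set $S$ of the $Py$ ticks following $I$ has $a(S)\ge4y$. Otherwise call it \emph{bad}.

\begin{lemma}\label{lem:good}
The good blocks cover at least $50H$ ticks.
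\end{lemma}

\begin{proof}
We select bad blocks $I_1,I_2,\dots$ from left to right. For each $I_r$ we choose a value $y_r\ge|I_r|$ for which the condition fails, and we let $S_r$ be the $Py_r$ ticks following $I_r$. We take $I_r$ to be the leftmost bad block that is not contained in $\bigcup_{q<r}(I_q\cup S_q)$, and we stop when there is none.

The block $I_{r+1}$ lies to the right of $I_r$ and is not contained in $S_r$, so it ends after $S_r$ does. The sets $S_r$ are therefore disjoint. They lie in $[0,2PH)$, so $\sum_ry_r\le2H$. By \eqref{eq:dense}, the bad blocks together hold at most
\[\sum_r\big(a(I_r)+a(S_r)\big)\le\sum_r(2y_r+4y_r)\le12H\]
occurrences. The good blocks hold the remaining $100H$ or more, and the lemma follows from \eqref{eq:dense}.
\end{proof}

\begin{lemma}\label{lem:climb}
With probability at least $49/50-o(1)$, we have $\hat f_{i^*}\ge f_{i^*}-113H$.
\end{lemma}

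\begin{proof}
Let $G$ be a fixed set of exactly $50H$ ticks in good blocks. The number of marks of $i^*$ in $G$ has mean $50$ and variance at most $50$. By Chebyshev's inequality, it is non-zero with probability at least $49/50$.

For $u\in G$, let $I$ be the good block containing $u$. Call $u$ \emph{quiet} if
\begin{equation}\label{eq:q1}
\sum_{j\in C(I)\setminus\{i^*\}}f_j(I)^2\le|I|^2/16,
\end{equation}
and if every node $B\ni u$ is spoiled by no item other than $i^*$ and satisfies
\begin{equation}\label{eq:q2}
\sum_{j\in C(B)\setminus\{i^*\}}f_j(W(B))^2\le\frac{RT_B^2}2,\qquad
\sum_{\substack{j\in C(B)\setminus\{i^*\}\\ \varphi(j)=\varphi(i^*)}}f_j(W(B))^2<\frac{T_B^2}{R^{16}} .
\end{equation}
Condition on $X(i^*,u)=1$. By Lemma \ref{lem:clock}(c), the sum in \eqref{eq:q1} has expectation at most $(|I|/H)\cdot DH|I|/P\le|I|^2/\lambda$. Likewise, the two sums in \eqref{eq:q2} have expectations at most $PDT_B^2$ and $PDT_B^2/R^{40}$. At most $\lambda$ nodes contain $u$. By Markov's inequality and Lemma \ref{lem:spoil}, the conditional probability that $u$ is not quiet is at most
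\[\frac{16}\lambda+\lambda\Big(\frac{2PD}R+\frac{PD}{R^{24}}+\frac1{R^2}\Big)=O(1/\lambda).\]
So the probability that $i^*$ is marked at some tick of $G$ that is not quiet is at most $(|G|/H)\cdot O(1/\lambda)=o(1)$.

We now assume that $i^*$ is marked at a quiet tick $u\in G$, and that $\mathcal E_0$ and the conclusion of Lemma \ref{lem:offers} hold. The rest of the argument is deterministic. Let $B_T$ be the node of threshold $T$ that contains $u$. Then $i^*\in C(B_T)$, and $B_T$ refuses no offer. We claim that for each $T=|I|,2|I|,\dots,H$, the item $i^*$ has been offered to $B_T$ by the time it has occurred $2T-2|I|$ times after $I$. For $T=|I|$, this time is the moment at which the clock leaves $I$.

For the base case, the clock does leave $I$, since $I$ is good and so $i^*$ occurs after it. We have $f_{i^*}(I)\ge|I|$, so by \eqref{eq:q1} the pair $(i^*,f_{i^*}(I))$ passes the test in Step 2. No pair with another item can pass, since its residual vector has norm at least $f_{i^*}(I)\ge|I|$. Thus $i^*$ is offered to $B_{|I|}$.

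Suppose that the claim holds for some $T\le H/2$. Consider the part of the stream from the time in the claim through the next $2T$ occurrences of $i^*$. These are among the first $4T$ occurrences after $I$. Since $I$ is good, they exist and arrive within the $PT$ ticks following $I$. These ticks lie in $W(B_T)$, because $I\subseteq B_T$. On this part of the stream, the input to the monitor of $B_T$ has squared norm at most $4T^2+RT^2/2\le RT^2$. By \eqref{eq:q2} and Lemma \ref{lem:monitor}(b), the counter with fingerprint $\varphi(i^*)$ is at least $2T-T/10\ge T$ by the end of it. By \eqref{eq:q2} and Lemma \ref{lem:monitor}(a), every report for this entry names $i^*$. So $i^*$ has been offered to $B_{2T}$, which proves the claim.

Now take $T=H$. Since $I$ is good for $y=H/2$, the first $2H$ occurrences of $i^*$ after $I$ are among its first $112H$ occurrences. The root therefore has an entry with fingerprint $\varphi(i^*)$ once $i^*$ has occurred $112H$ times. We apply Lemma \ref{lem:monitor}(b) at the root to the rest of the stream, using \eqref{eq:q2} and $\|f\|_2^2\le kH^2\le RH^2$. This gives $\hat f_{i^*}\ge f_{i^*}-112H-H/10$.
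\end{proof}

\begin{proposition}\label{prop:fixed}
Assume \eqref{eq:promise}, and fix any item $i$. With probability at least $0.97$, the output of \ttx{MaxEstimator}$(H)$ satisfies
\[f_i-113H\le\hat f_i\le f_i+H\qquad\text{and}\qquad\hat f_i\le v\le f_\ell+H .\]
W.h.p.\ the space used at every time $t$ is $O(K_t\log R)+\polylog(n)$ bits.
\end{proposition}

\begin{proof}
The lower bound on $\hat f_i$ is Lemma \ref{lem:climb} if $f_i\ge112H$, and is trivial otherwise. The inequality $\hat f_i\le v$ holds by definition.

At most $kR^{18}$ items are frequent at the root. With probability at least $1-R^{-2}$, the function $\varphi$ is injective on the set consisting of these items and $i$. In that case each root entry belongs to a single frequent item $j$, and all reports for the entry name $j$. By Lemma \ref{lem:monitor}(a), its counter is at most $f_j+H/10$. This gives both upper bounds.

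As for space, loads are non-decreasing, so Step 4 and Lemma \ref{lem:load} show that an open node $B$ has $O(w^t(W(B))/H+\lambda)$ entries at time $t$. By Lemma \ref{lem:clock}(b) there are $O(K_t+\lambda^2)$ entries in all, and each takes $O(\log R)$ bits. The clock, the seeds, the name $\ell$, and the $O(\lambda)$ other sketches take $\polylog(n)$ bits.
\end{proof}

\subsection{Dealing With Unknown $L_2$}\label{sec:unknown}

We now run \ttx{MaxEstimator} for several values of $H$. A value that is still much too large receives a proportionally small budget.

\begin{theorem}\label{thm:main}
For $\eps\in(0,1)$, there is a one-pass algorithm for insertion-only streams which, with probability at least $9/10$, returns a value $v$ and an item $\ell$ such that
\[|v-\|f\|_\infty|\le\eps\|f\|_2\qquad\text{and}\qquad f_\ell\ge\|f\|_\infty-\eps\|f\|_2 .\]
It uses $O(\eps^{-2}\log(1/\eps))+\polylog(n)$ bits of space.
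\end{theorem}

\begin{proof}
Let $\sqrt k$ be the least power of two that is at least $500/\eps$. We repeat every update $P\sqrt k$ times and scale the answer back at the end. For a non-empty stream we may thus assume $\|f\|_2\ge P\sqrt k$.

Using Fact \ref{fact:ams}, maintain the least power of two $\nu_t$ that is at least $\max_{s\le t}N(f^s)$. This sequence is non-decreasing, and w.h.p.\ $\|f^t\|_2\le\nu_t\le4\|f^t\|_2$ for all $t\ge1$. Fix such a sequence. For every power of two $H\ge P$, we run an independent copy of \ttx{MaxEstimator}$(H)$ on the updates $t$ for which
\[H\le\nu_t\le\sqrt k\,H,\qquad\text{with budget}\quad K_t=\sqrt k\,\nu_t/H .\]
The copy is \emph{live} during these updates, and it is \emph{retired} afterwards. The budgets are non-decreasing powers of two, and they satisfy \eqref{eq:promise}.

The prefix that a copy misses has $L_2$ norm less than $H$, so it holds fewer than $H$ occurrences of each item. Fix a copy, an item $i$, and a time $t$ at which the copy is live. By Proposition \ref{prop:fixed}, with probability at least $0.97$ its output at time $t$ satisfies
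\begin{equation}\label{eq:final}
f^t_i-114H\le\hat f_i\le f^t_i+H\qquad\text{and}\qquad\hat f_i\le v\le f^t_\ell+H .
\end{equation}

At the end of the stream we return $v$ and $\ell$ from the copy with $H=\nu_m/\sqrt k$, which is live. Taking $i$ to be a most frequent item in \eqref{eq:final}, we get
\[\|f\|_\infty-114H\le v\le f_\ell+H\le\|f\|_\infty+H.\]
Both guarantees follow, since $115H\le460\|f\|_2/\sqrt k\le\eps\|f\|_2$.

As for space, at any time $O(\log k)$ copies are live, and their budgets are distinct powers of two that are at most $k$. The budgets therefore sum to at most $2k$, and the total space is $O(k\log k+k\log\log n)+\polylog(n)$. The term $k\log\log n$ is $O(k\log k)$ if $k\ge\log n$, and is $\polylog(n)$ otherwise.
\end{proof}

\section{$L_2$ Point Queries}\label{sec:point}

By \eqref{eq:final}, the algorithm of Theorem \ref{thm:main} already answers point queries. To shorten its entries to $O(\log\log n)$ bits, we split the universe into groups that each need only $\polylog(n)$ entries. The one difficulty is that the queried item may be so heavy that it alone causes the relevant copy in its group to be retired. But in that case it is the mode of its group, so we learn its name and can count it exactly.

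\begin{theorem}\label{thm:point}
For $\eps\in(0,1)$, there is a one-pass algorithm for insertion-only streams which, for each fixed $i\in[n]$ given after the stream, returns $f_i$ to within $\eps\|f\|_2$ with probability at least $9/10$. It uses $O(\eps^{-2}\log\log n)+\polylog(n)$ bits of space.
\end{theorem}

\begin{proof}
Let $c_0\ge2$ be a constant such that the additive term in Theorem \ref{thm:main} is $O(\lambda^{c_0})$, and let $k_0=\Theta(\lambda^{c_0})$ be a power of four. Let $k\ge k_0$ be the least power of four with $\sqrt k\ge500/\eps$. We hash the items pairwise independently into $10^6k/k_0$ groups. In each group we run the algorithm of Theorem \ref{thm:main} with $k_0$ in place of $k$, and with the group's own norm estimates $\nu'_t$. Whenever a copy is retired, we keep its last output $(\ell,v)$, and from then on we add $1$ to $v$ at each occurrence of $\ell$. We also maintain the estimate $\nu_t$ for the whole stream. By repeating all updates equally often, we may assume that $H=\nu_m/\sqrt k$ is at least the value of $P$ that corresponds to $k_0$.

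To answer a query $i$, we consult the copy with this value of $H$ in the group of $i$. Since $\|f\|_2^2\le kH^2$, Markov's inequality shows that with probability $0.99$ the other items of the group have $L_2$ norm at most $\sqrt{k_0}H/100$. Assume this, and fix the groups and all norm estimates. There are three cases.

If the copy was never started, then $f_i\le\nu'_m<H$, and we answer $0$. If the copy is live, we answer $\hat f_i$, and \eqref{eq:final} bounds the error by $114H$.

Otherwise, let $t$ be the last update before the copy was retired. We answer with the stored counter if $\ell=i$, and with $0$ if not. The next update to the group raised its norm above $\sqrt{k_0}H/4$. Therefore $f_i^t\ge(\frac14-\frac1{100})\sqrt{k_0}H-1\ge\sqrt{k_0}H/5$. By \eqref{eq:final} we have $f^t_\ell\ge f_i^t-115H>\sqrt{k_0}H/100$, which forces $\ell=i$. Then \eqref{eq:final} also gives $|v-f_i^t|\le114H$, and the later occurrences are counted exactly.

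In every case the error is at most $114H\le\eps\|f\|_2$, and the total failure probability is at most $0.04+o(1)$. As for space, each group uses $O(k_0\log\log n)$ bits. This includes the $O(\lambda)$ stored pairs $(\ell,v)$. The total is $O(k\log\log n)$ bits, and $k=O(\eps^{-2}+k_0)$.
\end{proof}

\section{Lower Bounds}\label{sec:lb}

We now show that the leading term of Theorem \ref{thm:main} is necessary. In the \textsc{Index} problem, Alice holds $d$ bits and sends one message to Bob, who must output the bit at a position known only to him.

\begin{fact}[\cite{KNR}]\label{fact:index}
Every randomized one-way protocol that solves \textsc{Index} with probability $2/3$ uses $\Omega(d)$ bits, even with public randomness.
\end{fact}

The following reduction is standard, and we include it for completeness. It amounts to the $\Omega(k\log k)$ bound for one-way disjointness of sets of size $k$ \cite{BGMW,DKS}. The analogous bound for $L_1$ error is in \cite{BDW}.

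\begin{theorem}\label{thm:lb}
Let $n^{-1/2}\le\eps\le1/8$. Any one-pass algorithm for $L_\infty$ estimation or for the approximate mode problem uses $\Omega(\eps^{-2}\log\min\{1/\eps,\,2\eps^2n\})$ bits. This is $\Omega(\eps^{-2}\log(1/\eps))$ if $\eps\ge n^{-1/2+\gamma}$ for a constant $\gamma>0$. Any one-pass algorithm for point queries uses $\Omega(\eps^{-2})$ bits.
\end{theorem}

\begin{proof}
Let $s=\lfloor\eps^{-2}/16\rfloor\ge4$, and let $b$ be the largest power of two that is at most $\min\{s,n/s\}$. We identify a subset of the universe with $[s]\times\{0,1\}^{\log b}$. Alice views her $d=s\log b$ bits as strings $x_1,\dots,x_s\in\{0,1\}^{\log b}$. She inserts each item $(j,x_j)$ once, and sends the state of the algorithm to Bob.

Suppose Bob wants bit $r$ of $x_j$. For $L_\infty$ estimation, he inserts every item $(j,y)$ with $y_r=1$. Then $\|f\|_\infty$ is $2$ if his bit is $1$, and is $1$ otherwise. For the mode, he inserts every item $(j,y)$, so that $(j,x_j)$ is the only item of frequency $2$. In both cases $\|f\|_2^2\le s+b+2\le3s$, and hence $\eps\|f\|_2<1/2$. A correct answer thus reveals Bob's bit, and Fact \ref{fact:index} gives the bound.

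For point queries, Alice inserts the positions of the ones in an $s$-bit string, and Bob queries his position.
\end{proof}

\section{Conclusion}

We have shown that the maximum frequency of an insertion-only stream can be estimated with $L_2$ error without paying for the names of the heavy hitters. The size of the universe enters the space bound only through an additive polylogarithmic term, and the remaining term $\eps^{-2}\log(1/\eps)$ is optimal for $\eps\ge n^{-1/2+\Omega(1)}$.

We do not know whether the additive term can be reduced to $O(\log n)$, which would extend the tight bound to the range $1/\eps<\log^Cn$. The main obstacle in our construction is the clock, which keeps separate sketches at each of $\Theta(\log n)$ scales. It would also be useful to obtain the same space with polylogarithmic update time.

\end{document}
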